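\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Hen}{\mathcal{H}}
\newcommand{\Prob}{\mathcal{P}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{crl}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}

\begin{document}

\title[Uniform time-concavity of the entropy power]{Uniform time-concavity of the entropy power in the multiphasic formulation of the incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Brenier's multiphasic least action problem, the averaged entropy $H$ is known to be a convex function of time. We prove that in a bounded convex domain of $\R^d$ the function $e^{-H/d}$ is concave along every solution, with a gain proportional to the square of the action. No finiteness assumption is made on the entropy. The gain has no counterpart in optimal transport, nor on the torus. The dimension $d$, the exponent of the action and the dependence on the diameter are optimal in every convex domain. Conversely, in every non-convex Lipschitz domain even the convexity of $H$ fails. The main tool is a flow interchange inequality with a spatial weight.
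\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Arnold \cite{Arnold} described the motions of an ideal incompressible fluid as geodesics in the group of volume-preserving diffeomorphisms. To make the corresponding minimization problem solvable, Brenier \cite{Brenier89,Brenier99} allowed fluid particles to split. In the multiphasic version of his model, a bounded domain $\Omega\subset\R^d$ of volume one is filled by phases, labelled by the points $\alpha$ of a probability space $(\mathfrak A,\theta)$. Each phase has a probability density $\rho^\alpha_t$, prescribed at $t=0$ and $t=1$, and a velocity $v^\alpha_t$. One minimizes the action
\begin{equation}\label{eq:informal}
\A=\int_{\mathfrak A}\int_0^1\!\!\int_\Omega \frac12|v^\alpha_t|^2\rho^\alpha_t\dd x\dd t\dd\theta(\alpha)
\quad\text{subject to}\quad
\partial_t\rho^\alpha+\nabla\cdot(\rho^\alpha v^\alpha)=0,\quad \int_{\mathfrak A}\rho^\alpha_t\dd\theta(\alpha)=1,
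\end{equation}
with no flux through $\partial\Omega$.

Brenier \cite[Section 4]{Brenier03} conjectured that, for convex $\Omega$, the averaged entropy
\[
H(t)=\int_{\mathfrak A}\int_\Omega\rho^\alpha_t\ln\rho^\alpha_t\dd x\dd\theta(\alpha)
\]
is convex along solutions. Lavenant \cite{Lavenant} proved this for the solution with the least total entropy $\int_0^1H$, assuming that this quantity is finite. He also showed that the assumption holds if both $H(0)$ and $H(1)$ are finite. Baradat and Monsaingeon \cite{BM}, working on the torus, obtained the convexity for every solution. Chaintron and Lacker \cite{CL} then derived it from a general principle about sets that are invariant under a gradient flow. The conclusion of these works is $H''\geqslant0$. Our aim is to find out how convex $H$ really is. Informally, the answer is the following.

\begin{theo*}
Let $\Omega$ be convex, with diameter $R$. Along every solution of \eqref{eq:informal}, the entropy power $U=e^{-H/d}$ (equal to $0$ where $H=+\infty$) is concave, and
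\[
U(t)\geqslant\Big(1+\kappa_d\,t(1-t)\frac{\A^2}{R^4}\Big)\big((1-t)U(0)+tU(1)\big),
\]
where $\kappa_d>0$ depends only on $d$.
\end{theo*}

\begin{theo*}
In every convex domain, the number $d$ in the definition of $U$, the exponent of $\A$ and the factor $R^{-4}$ are optimal. In every non-convex Lipschitz domain, there are boundary data for which no solution has a convex averaged entropy.
\end{theo*}

\noindent The precise statements are Theorems \ref{th:main}, \ref{th:sharp} and \ref{th:converse}. Two consequences are worth stating now. First, if the entropy of a solution is finite at a single instant, possibly an endpoint, then it is finite on $(0,1)$ and integrable. Second, it is then \emph{strictly} convex unless the fluid is at rest. We do not determine the best value of $\kappa_d$, nor its order of magnitude in $d$.

With $\kappa_d=0$, the inequality is the incompressible analogue of the entropic curvature-dimension condition of Erbar, Kuwada and Sturm \cite{EKS}. The gain is of a different nature. Translations show that there is no gain for Wasserstein geodesics, nor for incompressible flows on the torus. The closest phenomenon is due to Carlen and Gangbo \cite{CG}: the entropy is strongly convex along the geodesics of the set of measures with given mean and variance. Strong convexity would correspond here to a gain linear in $\A$, and we show that such a gain is impossible.

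A formal computation explains the square. For a smooth solution with pressure $p$,
\[
H''(t)=\int_\Omega\Delta p_t+\int_{\mathfrak A}\int_\Omega|\nabla v^\alpha_t|^2\rho^\alpha_t\dd x\dd\theta(\alpha),
\]
and $\nabla p\cdot n\geqslant0$ on the boundary of a convex domain. The second moment of the fluid is constant in time, which gives $\int x\cdot\nabla p=2\A$. If $0\in\Omega$, it follows that
\[
\int_\Omega\Big(1-\frac{|x|^2}{R^2}\Big)\Delta p_t\geqslant\frac{4\A}{R^2}.
\]
So $\Delta p$ is at least of order $\A$. It deforms the phases by an amount of that order, and the deformation enters $H''$ quadratically.

\bigskip

To make this rigorous we discretize time, as in \cite{Lavenant}, and we also reduce to finitely many phases. A small entropic penalization makes the discrete densities Lipschitz. This device comes from \cite{LS}; see \cite{CMMS} for a related multiphase scheme. The argument of \cite{Lavenant} perturbs the discrete minimizer by the heat flow. We use instead the optimality conditions, from which the pressure can be eliminated \emph{pointwise}. The resulting inequality can be multiplied by any nonnegative weight and integrated by parts, as in the transport proofs of functional inequalities \cite{Cordero}. With the weight $1$, we find that the concavity of $U$ controls the fluctuations of the Jacobians of the transport maps. With the weight $1-|x|^2/R^2$, we find that these two quantities control the action. A second penalization forces the discrete minimizers to converge to any solution chosen in advance.

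Section \ref{sec:prelim} contains the notations and the precise statements. The discrete estimates are proved in Section \ref{sec:discrete} and passed to the limit in Section \ref{sec:limit}. Section \ref{sec:sharp} deals with optimality, and Section \ref{sec:converse} with non-convex domains.

\section{Notations, preliminary results and precise statements}\label{sec:prelim}

The set $\Omega\subset\R^d$ is the closure of a bounded connected open set with Lipschitz boundary. It has volume $1$ and diameter $R$, and its interior contains the origin. It is \emph{convex}, except in Theorem \ref{th:converse} and Section \ref{sec:converse}. We write $\Leb$ for the Lebesgue measure on $\Omega$ and identify absolutely continuous measures with their densities.

\subsection{The Wasserstein space}

The space $\Prob(\Omega)$ is compact for the quadratic Wasserstein distance $W_2$, and $W_2^2$ is jointly convex. The entropy is $\Hen(\mu)=\int\mu\ln\mu$ if $\mu\ll\Leb$, and $+\infty$ otherwise. It is nonnegative, convex and lower semi-continuous (l.s.c.). The next statement collects \cite[Propositions 7.17 and 7.18]{OTAM}, Brenier's theorem \cite{Brenier91} and \cite[Theorem 4.4]{McCann}.

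\begin{prop}\label{prop:OT}
Let $\mu,\nu$ be probability densities on $\Omega$, with $\mu>0$ a.e.
\begin{enumerate}
\item[(a)] The Kantorovich potential $\varphi$ from $\mu$ to $\nu$ for the cost $|x-y|^2/2$ is Lipschitz and unique up to a constant. For every bounded probability density $\mu'$, the right derivative of $s\mapsto\frac12W_2^2((1-s)\mu+s\mu',\nu)$ at $0$ is $\int\varphi\,(\mu'-\mu)$.
\item[(b)] The optimal plan is unique and induced by $T=\mathrm{id}-\nabla\varphi$. The optimal map from $\nu$ to $\mu$ is the a.e.\ inverse of $T$. Moreover, $T$ extends to a map $\R^d\to\Omega$ which is the gradient of a convex function.
\item[(c)] If $\nabla T$ is the density of the absolutely continuous part of the derivative of $T$, then $\mu=(\nu\circ T)\det\nabla T$ a.e.\ in $\Omega$.
\end{enumerate}
\end{prop}

\subsection{Curves of measures}

Let $\Gamma=C([0,1],\Prob(\Omega))$, with the uniform distance. The action of $\rho\in\Gamma$ is
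\[
A(\rho)=\frac12\int_0^1|\dot\rho_t|^2\dd t=\sup_{0=t_0<\dots<t_l=1}\ \sum_{k=0}^{l-1}\frac{W_2^2(\rho_{t_k},\rho_{t_{k+1}})}{2(t_{k+1}-t_k)}.
\]
It is convex and l.s.c., with compact sublevel sets \cite[Section 2]{Lavenant}. By \cite[Theorems 8.2.1 and 8.3.1]{AGS}, when it is finite,
\begin{equation}\label{eq:BB}
A(\rho)=\min_v\frac12\int_0^1\!\!\int|v_t|^2\dd\rho_t\dd t=\min_X\ \frac12\,\E\int_0^1|\dot X_t|^2\dd t.
\end{equation}
Here $v$ ranges over the fields such that $\partial_t\rho+\nabla\cdot(\rho v)=0$ in $(0,1)\times\R^d$, and $X$ over the random absolutely continuous paths in $\Omega$ such that $X_t$ has law $\rho_t$. These facts do not require $\Omega$ to be convex.

\subsection{The continuous problem}

We use the formulation of \cite{Lavenant}, in which the unknown is the law $Q\in\Prob(\Gamma)$ of the phases. Set
\[
m_t(Q)=\int\rho_t\dd Q(\rho),\qquad \A(Q)=\int A\dd Q,\qquad H_Q(t)=\int\Hen(\rho_t)\dd Q(\rho),\qquad U_Q=e^{-H_Q/d}\in[0,1].
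\]
For the weak convergence of measures, $\A$ is l.s.c.\ with compact sublevel sets, $(t,Q)\mapsto m_t(Q)$ is continuous, and $(t,Q)\mapsto H_Q(t)$ is l.s.c.

The boundary datum is a measure $\gamma\in\Prob(\Prob(\Omega)^2)$ under which both coordinates have mean $\Leb$. We call $Q$ \emph{admissible} if $(\rho_0,\rho_1)$ has law $\gamma$ under $Q$ and $m_t(Q)=\Leb$ for all $t$. A \emph{solution} is an admissible $Q$ with finite and minimal action. For convex $\Omega$, solutions exist for every $\gamma$ \cite[Theorem 2.12]{Lavenant}. Every solution of \eqref{eq:informal} gives a solution in this sense, with the same action and averaged entropy \cite[Section 5]{Lavenant}. We recall two standard properties.

\begin{lm}\label{lm:restrict}
Let $Q$ be a solution and $0\leqslant t_1<t_2\leqslant1$. The action of $Q$ on $[t_1,t_2]$ is $(t_2-t_1)\A(Q)$. The restriction of $Q$ to $[t_1,t_2]$, rescaled to $[0,1]$, is a solution for its own boundary datum, with action $(t_2-t_1)^2\A(Q)$.
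\end{lm}

\begin{proof}
Let $e$ be the action on $[0,t]$, where $0<t<1$. Reparametrize all curves piecewise affinely, so that this part is run in time $s$. The action becomes $\frac ts e+\frac{1-t}{1-s}(\A(Q)-e)$. It is minimal at $s=t$, which gives $e=t\A(Q)$. Next, a better competitor on $[t_1,t_2]$ could be glued to the rest of $Q$, after disintegrating both with respect to $(\rho_{t_1},\rho_{t_2})$. This would contradict the minimality of $Q$.
\end{proof}

Here are our results.

\begin{theo}\label{th:main}
Let $\Omega$ be convex and let $Q$ be any solution. For $0\leqslant t_1<t_2\leqslant1$ and $s\in[0,1]$,
\begin{equation}\label{eq:main}
U_Q((1-s)t_1+st_2)\geqslant\Big(1+\kappa_d\,s(1-s)\frac{(t_2-t_1)^4\A(Q)^2}{R^4}\Big)\big((1-s)U_Q(t_1)+sU_Q(t_2)\big),
\end{equation}
where $\kappa_d=10^{-13}d^{-4}$.
\end{theo}

\begin{crl}
Let $\Omega$ be convex and let $Q$ be a solution with $H_Q(t_0)<+\infty$ for some $t_0\in[0,1]$. Then
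\[
H_Q(t)\leqslant H_Q(t_0)-d\ln\min(t,1-t)\qquad\text{for all }t\in(0,1).
\]
If moreover $\A(Q)>0$, then $U_Q$ is strictly concave and $H_Q$ is strictly convex on $(0,1)$.
\end{crl}

\begin{proof}
The function $U_Q$ is concave and nonnegative, so $U_Q(t)\geqslant\min(t,1-t)\,U_Q(t_0)>0$. If $\A(Q)>0$, then \eqref{eq:main} shows that $U_Q$ is not affine on any interval.
\end{proof}

\begin{theo}\label{th:sharp}
Let $\Omega$ be convex.
\begin{enumerate}
\item[(i)] There is a solution $Q$ such that $e^{-H_Q/d'}$ is not concave for any $0<d'<d$.
\item[(ii)] Inequality \eqref{eq:main} fails if $\kappa_d$ is replaced by a sufficiently large constant depending only on $d$.
\item[(iii)] There are a constant $C$ and solutions $Q$, with arbitrarily small positive action, such that
\[
H_Q(t)\geqslant\max(H_Q(0),H_Q(1))-C\A(Q)^2\qquad\text{for all }t\in[0,1],
\]
the right-hand side being finite. In particular, the exponent of $\A(Q)$ in \eqref{eq:main} cannot be lowered.
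\end{enumerate}
\end{theo}

\begin{theo}\label{th:converse}
Suppose that $\Omega$ is not convex. There is a boundary datum, made of two phases with bounded densities, for which solutions exist and none of them has a convex averaged entropy.
\end{theo}

\section{Analysis of a discrete problem}\label{sec:discrete}

Fix a multiple $N$ of $8$, and set $\tau=1/N$ and $t_k=k\tau$. Fix finitely many weights $\theta_j>0$ with sum $1$, and two parameters $\lambda,\varepsilon>0$. We are also given reference probability densities $\bar\rho^j_k$, $0\leqslant k\leqslant N$. They are bounded below by a positive constant and satisfy $\sum_j\theta_j\bar\rho^j_k=1$.

A \emph{competitor} is a family of probability densities $\rho^j_k$ such that $\sum_j\theta_j\rho^j_k=1$ for all $k$, and $\rho^j_k=\bar\rho^j_k$ for $k\in\{0,N\}$. Note that $\rho^j_k\leqslant1/\theta_j$. To a competitor we attach
\[
w_k=\sum_j\theta_jW_2^2(\rho^j_k,\rho^j_{k+1}),\qquad H_k=\sum_j\theta_j\Hen(\rho^j_k),\qquad U_k=e^{-H_k/d}\in(0,1],
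\]
\[
\A^N=\sum_{k=0}^{N-1}\frac{w_k}{2\tau},\qquad \D=\frac\tau2\sum_{k=1}^{N-1}\sum_j\theta_jW_2^2(\rho^j_k,\bar\rho^j_k).
\]
The discrete problem is
\begin{equation}\label{eq:DP}\tag{DP}
\min\Big\{\A^N+\lambda\D+\varepsilon\sum_{k=1}^{N-1}H_k\Big\},
\end{equation}
the minimum being taken over all competitors. It is attained, by compactness and lower semi-continuity. In this section $(\rho^j_k)$ is a minimizer.

\subsection{Elimination of the pressure}

\begin{prop}\label{prop:EL}
Let $0<k<N$. Each $\rho^j_k$ is Lipschitz and positive on $\Omega$. Let $T^j_\pm$ and $T^j_0$ be the optimal maps from $\rho^j_k$ to $\rho^j_{k\pm1}$ and to $\bar\rho^j_k$. Then, a.e.\ in $\Omega$,
\begin{equation}\label{eq:pointwise}
\sum_j\theta_j\nabla\rho^j_k\cdot\Big[(T^j_+-x)+(T^j_--x)+\lambda\tau^2(T^j_0-x)\Big]\geqslant0.
\end{equation}
\end{prop}

\begin{proof}
We vary only the densities at time $t_k$, and drop the index $k$. Replace each $\rho^j$ by $(1-s)\rho^j+s$, which gives a competitor. By convexity, the Wasserstein terms increase by at most $Cs$, while
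\[
\Hen((1-s)\rho^j+s)\leqslant(1-s)\Hen(\rho^j)+\Leb(\{\rho^j=0\})\,s\ln s.
\]
Letting $s\to0$, minimality forces $\rho^j>0$ a.e.

Proposition \ref{prop:OT} now applies. Let $\varphi^j_\pm,\varphi^j_0$ be the potentials of the three maps, and let $\Phi_j=(\varphi^j_++\varphi^j_-)/\tau+\lambda\tau\varphi^j_0$. Differentiating along segments and using the convexity of $\Hen$, we see that $(\rho^j)$ minimizes
\begin{equation}\label{eq:linearized}
\sum_j\theta_j\Big(\int\Phi_j\mu^j+\varepsilon\Hen(\mu^j)\Big)
\end{equation}
among the families of probability densities with $\sum_j\theta_j\mu^j=1$.

For a vector $c=(c_j)$, let $P_c=\varepsilon\ln\sum_j\theta_je^{(c_j-\Phi_j)/\varepsilon}$. The function $c\mapsto\sum_j\theta_jc_j-\int P_c$ is unchanged when the same constant is added to all $c_j$. It is bounded above by $\sum_j\theta_jc_j-\max_jc_j+C$, hence it has a maximum point $c$. At this point the functions $\hat\rho^j=e^{(c_j-\Phi_j-P_c)/\varepsilon}$ have integral $1$, and $\sum_j\theta_j\hat\rho^j=1$. Up to an additive constant, \eqref{eq:linearized} equals $\varepsilon\sum_j\theta_j\int\mu^j\ln(\mu^j/\hat\rho^j)$. Therefore $\rho^j=\hat\rho^j$, which is Lipschitz and positive, and
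\[
\nabla\Phi_j+\nabla P_c+\varepsilon\frac{\nabla\rho^j}{\rho^j}=0\qquad\text{a.e.}
\]
Take the scalar product with $\theta_j\nabla\rho^j$ and sum over $j$. The pressure $P_c$ disappears because $\sum_j\theta_j\nabla\rho^j=0$. We obtain $\sum_j\theta_j\nabla\rho^j\cdot\nabla\Phi_j\leqslant0$, which is \eqref{eq:pointwise}.
\end{proof}

\subsection{A weighted flow interchange inequality}

The convexity of $\Omega$ enters through the sign of a boundary term.

\begin{lm}\label{lm:ibp}
Let $\mu$ be a positive Lipschitz probability density, and let $T$ be the optimal map from $\mu$ to a density $\nu$. For every nonnegative $a\in C^1(\Omega)$,
\[
\int_\Omega a\,\nabla\mu\cdot(T-x)\leqslant\int_\Omega\Big[d\,a\Big(1-\Big(\frac{\mu}{\nu\circ T}\Big)^{1/d}\Big)-\nabla a\cdot(T-x)\Big]\mu.
\]
\end{lm}

\begin{proof}
Extend $T$ as in Proposition \ref{prop:OT}(b), and let $T_h=T*\zeta_h$, where $\zeta_h\geqslant0$ is a mollifier. Since $\Omega$ is convex, $T_h$ takes its values in $\Omega$, and $(T_h-x)\cdot n\leqslant0$ a.e.\ on $\partial\Omega$, $n$ being the outward normal. The distributional divergence of $T$ is a nonnegative measure, so $\nabla\cdot T_h\geqslant(\operatorname{tr}\nabla T)*\zeta_h$. The divergence theorem gives
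\[
\int_\Omega\nabla(a\mu)\cdot(T_h-x)\leqslant\int_\Omega a\mu\,\big(d-(\operatorname{tr}\nabla T)*\zeta_h\big).
\]
Let $h\to0$, and use $\operatorname{tr}\nabla T\geqslant d(\det\nabla T)^{1/d}$ together with Proposition \ref{prop:OT}(c).
\end{proof}

It is convenient to follow a random particle. Draw $j$ with probability $\theta_j$, then draw $X_0$ with law $\rho^j_0$. Let $X_{k+1}$ be the image of $X_k$ by the optimal map from $\rho^j_k$ to $\rho^j_{k+1}$. Each $X_k$ has law $\Leb$, and $\E|X_{k+1}-X_k|^2=w_k$. Define $J_k$ and $Z_k$ by
\[
J_k=\Big(\frac{\rho^j_k(X_k)}{\rho^j_{k+1}(X_{k+1})}\Big)^{1/d}=\frac{U_{k+1}}{U_k}\,e^{Z_k}.
\]
The variable $Z_k$ is bounded. It has mean zero because $\E\ln J_k=(H_k-H_{k+1})/d$. Finally, let $b(x)=1-|x|^2/R^2$, so that $0\leqslant b\leqslant1$ and $|\nabla b|\leqslant2/R$ on $\Omega$.

\begin{prop}
For $0<k<N$,
\begin{align}
0&\leqslant\E\big[2-J_k-J_{k-1}^{-1}\big]+3\lambda\tau^2,\label{eq:one}\\
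\frac{w_{k-1}+w_k}{dR^2}&\leqslant\E\big[b(X_k)(2-J_k-J_{k-1}^{-1})\big]+3\lambda\tau^2.\label{eq:two}
\end{align}
\end{prop}

\begin{proof}
Multiply \eqref{eq:pointwise} by $a\in\{1,b\}$, integrate, and apply Lemma \ref{lm:ibp} to each term. For $T^j_0$, the right-hand side in the lemma is at most $d+2\leqslant3d$. Since $T^j_\pm(X_k)=X_{k\pm1}$, we get
\[
\E\big[\nabla a(X_k)\cdot(X_{k+1}+X_{k-1}-2X_k)\big]\leqslant d\,\E\big[a(X_k)(2-J_k-J_{k-1}^{-1})\big]+3d\lambda\tau^2.
\]
For $a=1$ this is \eqref{eq:one}. By incompressibility $\E|X_{k\pm1}|^2=\E|X_k|^2$, hence
\[
-2\,\E[X_k\cdot(X_{k\pm1}-X_k)]=\E|X_{k\pm1}-X_k|^2.
\]
For $a=b$ the left-hand side is therefore $(w_{k-1}+w_k)/R^2$, which gives \eqref{eq:two}.
\end{proof}

\subsection{Concavity at the discrete level}

Let $M=\max_kU_k$, and let $\A^N_{\mathrm{mid}}=\sum_{3N/8\leqslant k<5N/8}w_k/(2\tau)$ be the discrete action on $[3/8,5/8]$.

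\begin{theo}\label{th:discrete}
Assume that $\lambda\leqslant M/8$. There is $S\geqslant0$ such that
\begin{equation}\label{eq:green}
U_k\geqslant(1-t_k)U_0+t_kU_N+\tfrac14t_k(1-t_k)MS-\lambda\qquad\text{for }0\leqslant k\leqslant N,
\end{equation}
and
\begin{equation}\label{eq:lower}
\frac{\A^N_{\mathrm{mid}}}{16\,dR^2}\leqslant S+3\lambda+\sqrt{8S}\,\Big(1+\frac{\sqrt{\A^N}}R\Big).
\end{equation}
\end{theo}

\begin{proof}
Set $\psi(z)=e^z-1-z\geqslant0$ and $u_k=U_kU_{k+1}$. Define
\[
\sigma_k=2U_k-U_{k+1}-U_{k-1}+3\lambda\tau^2,\qquad S=\frac1{\tau M}\sum_{k=N/4}^{3N/4}\sigma_k.
\]
We have $U_k^2J_k=u_ke^{Z_k}$ and $U_k^2J_{k-1}^{-1}=u_{k-1}e^{-Z_{k-1}}$. Consequently
\begin{equation}\label{eq:expand}
U_k^2(2-J_k-J_{k-1}^{-1})=U_k(\sigma_k-3\lambda\tau^2)+u_{k-1}Z_{k-1}-u_kZ_k-u_k\psi(Z_k)-u_{k-1}\psi(-Z_{k-1}).
\end{equation}

\emph{Step 1: the weight $1$.} Insert \eqref{eq:expand} in \eqref{eq:one}. As the $Z_k$ have mean zero and $U_k\leqslant1$,
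\[
u_k\,\E\psi(Z_k)+u_{k-1}\,\E\psi(-Z_{k-1})\leqslant U_k\sigma_k.
\]
In particular $\sigma_k\geqslant0$. Sum over $N/4\leqslant k\leqslant3N/4$ and use $\psi(z)+\psi(-z)\geqslant z^2$. With $K=\{N/4,\dots,3N/4-1\}$, this gives
\begin{equation}\label{eq:fluct}
\sum_{k\in K}u_k\,\E Z_k^2\leqslant\tau M^2S.
\end{equation}
The sequence $V_k=U_k+\frac32\lambda t_k(1-t_k)$ satisfies $0\leqslant V_k-U_k\leqslant\lambda$ and $2V_k-V_{k+1}-V_{k-1}=\sigma_k$. It is therefore concave, and
\[
V_k=(1-t_k)U_0+t_kU_N+\frac1\tau\sum_{l=1}^{N-1}G(t_k,t_l)\sigma_l,\qquad G(t,s)=\min(t,s)-ts.
\]
Since $G\geqslant0$, and $G(t,s)\geqslant t(1-t)/4$ for $s\in[1/4,3/4]$, we obtain \eqref{eq:green}. Concavity also gives $V_k\geqslant\min(t_k,1-t_k)M$, so that
\begin{equation}\label{eq:mid}
U_k\geqslant\tfrac38M-\lambda\geqslant\tfrac14M\qquad\text{if }3/8\leqslant t_k\leqslant5/8.
\end{equation}

\emph{Step 2: the weight $b$.} Insert \eqref{eq:expand} in \eqref{eq:two}. Since $0\leqslant b\leqslant1$, $\psi\geqslant0$ and $\sigma_k\geqslant0$,
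\[
\frac{U_k^2w_k}{dR^2}\leqslant M\sigma_k+3\lambda\tau^2M^2+\E\big[b(X_k)(u_{k-1}Z_{k-1}-u_kZ_k)\big].
\]
Let $\chi_k=(1-|4t_k-2|)_+$. This cutoff vanishes unless $1/4<t_k<3/4$, and it is at least $1/2$ if $3/8\leqslant t_k\leqslant5/8$. Multiply by $\chi_k$ and sum over $k$. Using \eqref{eq:mid} on the left and a summation by parts on the right, we find
\begin{equation}\label{eq:summed}
\tau M^2\frac{\A^N_{\mathrm{mid}}}{16\,dR^2}\leqslant\tau M^2(S+3\lambda)+\sum_{k\in K}u_k\,\E[Y_kZ_k],
\end{equation}
where $Y_k=\chi_{k+1}b(X_{k+1})-\chi_kb(X_k)$. We have $|Y_k|\leqslant4\tau+\frac2R|X_{k+1}-X_k|$ and $u_k\leqslant M^2$, hence
\[
\Big(\sum_{k\in K}u_k\,\E Y_k^2\Big)^{1/2}\leqslant M\Big(\sqrt{8\tau}+\frac2R\sqrt{2\tau\A^N}\Big).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:fluct}, the last sum in \eqref{eq:summed} is at most $\tau M^2\sqrt{8S}\,(1+\sqrt{\A^N}/R)$. This proves \eqref{eq:lower}.
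\end{proof}

\section{From the discrete problems to an arbitrary solution}\label{sec:limit}

Fix a solution $Q$. We first choose discrete problems whose minimizers converge to $Q$.

\subsection{Choice of the discrete data}

Let $n\geqslant1$. Since $Q$ is tight, $\Gamma$ has a finite Borel partition $(C_j)$ in which one cell has mass at most $1/n$ and all the others have diameter at most $1/n$. Discard the cells of zero mass and set
\[
\theta_j=Q(C_j),\qquad\bar\rho^j_t=\Big(1-\frac1n\Big)\frac1{\theta_j}\int_{C_j}\rho_t\dd Q(\rho)+\frac1n\Leb,\qquad\bar Q_n=\sum_j\theta_j\delta_{\bar\rho^j}.
\]
Then $\sum_j\theta_j\bar\rho^j_t=\Leb$, so that $1/n\leqslant\bar\rho^j_t\leqslant1/\theta_j$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\A(\bar Q_n)\leqslant\A(Q),\qquad H_{\bar Q_n}\leqslant H_Q.
\end{equation}
If $\rho$ belongs to a cell $C_j$ of diameter at most $1/n$, then $W_2^2(\rho_t,\bar\rho^j_t)\leqslant n^{-2}+R^2/n$ for all $t$, by convexity. Hence $\bar Q_n\to Q$.

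We take $N=8n$ and $\bar\rho^j_k=\bar\rho^j_{t_k}$. Any competitor defines an element $\sum_j\theta_j\delta_{\rho^j}$ of $\Prob(\Gamma)$, which we call its \emph{interpolation}: the curve $\rho^j$ joins the successive $\rho^j_k$ by constant-speed Wasserstein geodesics. The action of the interpolation is $\A^N$, and its action on $[3/8,5/8]$ is $\A^N_{\mathrm{mid}}$.

\begin{prop}\label{prop:select}
There are $\lambda_n>0$ and $\varepsilon_n>0$, with $\lambda_n\to0$, such that the interpolations $Q_n$ of minimizers of \eqref{eq:DP} satisfy $Q_n\to Q$ and $\A(Q_n)\leqslant\A(Q)+1/n$.
\end{prop}

\begin{proof}
Let $e_n$ be the minimum of $\A^N$ over all competitors. The reference family is a competitor, so $e_n\leqslant\A(Q)$ by \eqref{eq:jensen}. The interpolations of competitors attaining $e_n$ thus form a relatively compact sequence. They have the boundary datum of $\bar Q_n$ and are incompressible at the times $t_k$, so every limit point is admissible. By lower semi-continuity and the minimality of $Q$, we get $e_n\to\A(Q)$.

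Set $\lambda_n=(\A(Q)-e_n+1/n)^{1/2}$, and choose $\varepsilon_n$ so that $\varepsilon_n\sum_kH_{\bar Q_n}(t_k)\leqslant1/n$. Comparing a minimizer of \eqref{eq:DP} with the reference family gives
\[
\A^N+\lambda_n\D\leqslant\A(Q)+1/n.
\]
This proves the bound on the action. As $\A^N\geqslant e_n$, it also gives $\D\leqslant\lambda_n$. For $t\in[t_k,t_{k+1}]$, every curve satisfies $W_2^2(\rho_t,\rho_{t_k})\leqslant2\tau A(\rho)$. By the triangle inequality,
\[
\sum_j\theta_j\int_0^1W_2^2(\rho^j_t,\bar\rho^j_t)\dd t\leqslant6\D+6\tau\big(\A(Q_n)+\A(\bar Q_n)\big)\longrightarrow0.
\]
The couplings $\sum_j\theta_j\delta_{(\rho^j,\bar\rho^j)}$ of $Q_n$ and $\bar Q_n$ are tight, and the last estimate shows that their limit points are carried by the diagonal of $\Gamma^2$. Therefore $Q_n\to Q$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

By Lemma \ref{lm:restrict}, it is enough to prove \eqref{eq:main} for the whole interval $[0,1]$. We may assume that $M_0=\max(U_Q(0),U_Q(1))$ is positive, since otherwise the right-hand side vanishes.

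Consider the minimizers of Proposition \ref{prop:select}. By \eqref{eq:jensen}, they satisfy $U_0\geqslant U_Q(0)$, $U_N\geqslant U_Q(1)$ and $M\geqslant M_0$. Theorem \ref{th:discrete} therefore applies for large $n$ and provides numbers $S_n$. Inequality \eqref{eq:green} at time $1/2$ gives $S_n\leqslant16(1+\lambda_n/M_0)$. Along a subsequence, $S_n\to S\in[0,16]$.

Fix $s\in[0,1]$, and choose indices $k=k(n)$ with $t_k\to s$. By lower semi-continuity of the entropy, $U_Q(s)\geqslant\limsup_nU_k$. Thus \eqref{eq:green} yields
\begin{equation}\label{eq:almost}
U_Q(s)\geqslant\Big(1+\frac S4\,s(1-s)\Big)\big((1-s)U_Q(0)+sU_Q(1)\big).
\end{equation}

It remains to bound $S$ from below. Let $y=\A(Q)/R^2$. The action on $[3/8,5/8]$ is l.s.c., so $\liminf_n\A^N_{\mathrm{mid}}\geqslant\A(Q)/4$ by Lemma \ref{lm:restrict}. Passing to the limit in \eqref{eq:lower}, and using $\sqrt S\leqslant4$,
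\[
\frac y{64\,d}\leqslant S+\sqrt{8S}\,(1+\sqrt y)\leqslant7\sqrt S\,(1+\sqrt y).
\]
A first consequence is $\sqrt y-1\leqslant y/(1+\sqrt y)\leqslant1792\,d$, so that $1+\sqrt y\leqslant1794\,d$. Inserting this bound in the same inequality gives $y\leqslant10^6d^2\sqrt S$. Hence $S/4\geqslant\kappa_dy^2$, and \eqref{eq:almost} concludes the proof. \qed

\section{Optimality of the result}\label{sec:sharp}

\subsection{The dimension and the diameter}

\begin{proof}[Proof of Theorem \ref{th:sharp}(i) and (ii)]
Let $Q$ be a solution for $\gamma=\int_\Omega\delta_{(\delta_x,\Leb)}\dd x$. Then $H_Q(0)=+\infty$ and $H_Q(1)=0$. The relative entropy of $\mu$ with respect to the Gaussian density $(\pi t^2)^{-d/2}e^{-|\cdot-x|^2/t^2}$ is nonnegative, that is,
\[
\Hen(\mu)\geqslant-d\ln t-\tfrac d2\ln\pi-t^{-2}W_2^2(\delta_x,\mu).
\]
Lemma \ref{lm:restrict} gives $\int W_2^2(\rho_0,\rho_t)\dd Q\leqslant2t^2\A(Q)$. Hence $H_Q(t)\geqslant-d\ln t-C$. If $e^{-H_Q/d'}$ is concave, then $H_Q(t)\leqslant-d'\ln t$, and letting $t\to0$ gives $d'\geqslant d$. This is (i).

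Shrink $\Omega$ by the factor $1/3$ towards each end of a diameter. We obtain two subsets of volume $3^{-d}$, at distance at least $R/3$ from each other. Thus $\A(Q)\geqslant\frac12\iint_{\Omega^2}|x-z|^2\dd x\dd z\geqslant9^{-d-1}R^2$. If \eqref{eq:main} holds with a constant $\kappa$, then
\[
1\geqslant U_Q(1/2)\geqslant\frac12\Big(1+\frac{\kappa\A(Q)^2}{4R^4}\Big),
\]
so $\kappa\leqslant4\cdot81^{d+1}$. This is (ii).
\end{proof}

\subsection{The exponent of the action}

We use the classical calibration inequality. Let $\phi$ be smooth on $[0,1]\times\R^d$, and set $p=-\partial_t\phi-\frac12|\nabla\phi|^2$. From \eqref{eq:BB} and $\frac12|v|^2\geqslant v\cdot\nabla\phi-\frac12|\nabla\phi|^2$, every $\rho\in\Gamma$ satisfies
\begin{equation}\label{eq:calib}
A(\rho)-\int_0^1\!\!\int p_t\dd\rho_t\dd t\geqslant\int\phi_1\dd\rho_1-\int\phi_0\dd\rho_0,
\end{equation}
with equality if $\rho$ is transported by $\nabla\phi$.

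\begin{proof}[Proof of Theorem \ref{th:sharp}(iii)]
We let phases of small total mass $\eta$ translate through an ambient phase. Constants $C$ do not depend on $\eta$.

Choose $\ell>0$ with $B(0,3\ell)\subset\Omega$. Let $\mu=f^2$ be a probability density, where $f$ is smooth, radial and supported in $B(0,\ell)$. Let $\varsigma$ be the uniform probability measure on the sphere $\{|v|=\ell\}$. For small $\eta>0$, set
\[
\mu^v_t=\mu(\cdot-tv),\qquad g_t=\int\mu^v_t\dd\varsigma(v),\qquad \beta_t=\frac{1-\eta g_t}{1-\eta},\qquad Q^0=\eta\int\delta_{\mu^v}\dd\varsigma(v)+(1-\eta)\delta_\beta.
\]
The plan $Q^0$ is incompressible. The function $\partial_tg_t$ is smooth and radial, with mean zero. It is the divergence of the smooth radial field
\[
F_t(x)=x\int_0^1\partial_tg_t(sx)\,s^{d-1}\dd s,
\]
which vanishes for $|x|\geqslant2\ell$. The curve $\beta$ is transported by $\eta F/(1-\eta g)$. This field is radial, hence equal to $\nabla\phi$ for a smooth $\phi$. We have $A(\beta)\leqslant C\eta^2$, and the associated $p$ satisfies $|\nabla p|\leqslant C\eta$.

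Let $Q$ be a solution with the boundary datum of $Q^0$. Split it according to the endpoints as $Q=\eta Q'+(1-\eta)Q''$, where $Q''$ is carried by the curves from $\beta_0$ to $\beta_1$. Consider a curve $\rho$ of finite action from $\mu$ to $\mu^v_1$, and an optimal $X$ in \eqref{eq:BB}. Since $\E[X_1-X_0]=v$,
\begin{equation}\label{eq:close}
W_2^2(\rho_t,\mu^v_t)\leqslant\E|X_t-X_0-tv|^2\leqslant\E\int_0^1|\dot X_s-v|^2\dd s=2A(\rho)-\ell^2.
\end{equation}
Let $\Delta=2\A(Q')-\ell^2\geqslant0$. By convexity, $W_2^2(m_t(Q'),g_t)\leqslant\Delta$. Incompressibility gives $(1-\eta)(m_t(Q'')-\beta_t)=\eta(g_t-m_t(Q'))$. Integrating \eqref{eq:calib} with respect to $Q''$, and using the equality for $\beta$, we obtain
\[
0\geqslant\A(Q)-\A(Q^0)\geqslant\frac{\eta\Delta}2+\eta\int_0^1\!\!\int p_t\dd\big(g_t-m_t(Q')\big)\dd t\geqslant\frac{\eta\Delta}2-C\eta^2\sqrt\Delta.
\]
Therefore $\sqrt\Delta\leqslant C\eta$.

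The density $\mu$ has finite Fisher information $I=4\int|\nabla f|^2$. The HWI inequality \cite{OV} states that $\Hen(\rho_t)\geqslant\Hen(\mu^v_t)-\sqrt I\,W_2(\rho_t,\mu^v_t)$. Together with \eqref{eq:close} and $H_{Q''}\geqslant0$, it gives
\[
H_Q(t)\geqslant\eta\Hen(\mu)-\eta\sqrt{I\Delta}\geqslant\eta\Hen(\mu)-C\eta^2.
\]
For $i=0,1$ we have $\Hen(\beta_i)\leqslant\int(\beta_i-1)^2\leqslant C\eta^2$, hence $H_Q(i)\leqslant\eta\Hen(\mu)+C\eta^2$. Finally, $\eta\ell^2/2\leqslant\A(Q)\leqslant C\eta$. The claim follows.
\end{proof}

\subsection{Power functionals}

In optimal transport, the dimension also appears through the convexity of $-\int\mu^{1-1/d}$, see \cite{McCann}. That property does not survive the incompressibility constraint, and no other power does better.

\begin{prop}
Let $\Omega=[0,1]^d$ and $q\in(0,+\infty)\setminus\{1\}$. There is a solution $Q$, with uniformly bounded densities, for which $t\mapsto\frac1{q-1}\int\big(\int\rho_t^q\big)\dd Q(\rho)$ is not convex.
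\end{prop}

\begin{proof}
Everything will depend only on the first coordinate, so we write the proof for $d=1$. Take a nonzero $w\in C_c^\infty(0,1)$ and let $p=-w^2/2$. The flow
\[
\dot X=w(X)\cos\Theta,\qquad\dot\Theta=-w'(X)\sin\Theta,\qquad(X_0,\Theta_0)=(x,\vartheta)
\]
preserves the area on $[0,1]\times(\R/2\pi\mathbf Z)$, and satisfies $\ddot X=-p'(X)$. After multiplying $w$ by a small constant, we have $J_t:=\partial_xX_t\geqslant1/2$ for $t\in[0,1]$. For fixed $\vartheta$, the maps $X_t(\cdot,\vartheta)$ then form the flow of a smooth field $\partial_x\phi$, and we can choose $\phi$ so that $\partial_t\phi+\frac12|\partial_x\phi|^2=-p$. By \eqref{eq:calib}, every curve carried by one of these flows minimizes $A(\rho)-\iint p\,\rho$ for its endpoints. Any incompressible superposition of such curves is therefore a solution.

For each $\vartheta$, cut $[0,1]$ into finitely many intervals. Start a phase from the uniform distribution on each interval $I$, with weight $|I|\dd\vartheta/2\pi$. This superposition is incompressible. If $L(x,\vartheta)$ is the length of the interval containing $x$, the functional and its second derivative at $t=0$ are
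\[
\frac1{q-1}\iint(LJ_t)^{1-q}\,\frac{\dd x\dd\vartheta}{2\pi}
\qquad\text{and}\qquad
\iint L^{1-q}\big(p''(x)+q\,w'(x)^2\cos^2\vartheta\big)\frac{\dd x\dd\vartheta}{2\pi}.
\]
The last bracket is negative on a small closed rectangle around $(x_0,\pi/2)$, where $p''(x_0)<0$. Choose the intervals much shorter inside this rectangle than outside if $q>1$, and much longer if $q<1$. The second derivative is then negative.
\end{proof}

\section{Necessity of the convexity of the domain}\label{sec:converse}

In this section $\Omega$ is not convex. We first treat a single phase without the incompressibility constraint. Han \cite{Han} proved that displacement convexity of the entropy forces the convexity of a Lipschitz domain whose boundary is $C^2$ outside a negligible set. We give a direct argument for Lipschitz domains of $\R^d$.

\begin{lm}\label{lm:shadow}
There are bounded probability densities $\mu_0,\mu_1$ and a time $s\in(0,1)$ such that every curve $\mu\in\Gamma$ of least action from $\mu_0$ to $\mu_1$ satisfies $\Hen(\mu_s)>(1-s)\Hen(\mu_0)+s\Hen(\mu_1)$.
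\end{lm}

\begin{proof}
Let $c(x,y)$ be the minimum of $\frac12\int_0^1|\dot\omega|^2$ over the paths $\omega$ in $\Omega$ from $x$ to $y$. It is bounded and continuous, since $\Omega$ is connected and Lipschitz. Minimizing paths have constant speed and are affine away from $\partial\Omega$. Choose open balls $B,B'$, with closures in the interior of $\Omega$, such that no segment from $B$ to $B'$ is contained in $\Omega$.

\emph{Step 1: semiconcavity.} There is $s\in(0,1/2)$ such that the minimizing paths $\omega$ from $x\in B$ to $y\in B'$ stay uniformly away from $\partial\Omega$ on $[0,s]$ and on $[1-s,1]$. Perturbing these two pieces affinely gives, for small $h$ and $k$,
\[
c(x+h,y+k)\leqslant c(x,y)-\dot\omega_0\cdot h+\dot\omega_1\cdot k+\frac{|h|^2+|k|^2}{2s}.
\]
So $c$ is locally semiconcave on $B\times B'$, and $(-\dot\omega_0,\dot\omega_1)$ is a supergradient. By Alexandrov's theorem \cite[Theorem 14.25]{Villani}, the superdifferential has a first-order expansion at a.e.\ $(x,y)$. At such a point, every minimizing path from $x+h$ to $y+k$ satisfies
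\begin{equation}\label{eq:alex}
-\dot\omega_0=\nabla_xc(x,y)+D^2_{xx}c\,h+D^2_{xy}c\,k+o(|h|+|k|).
\end{equation}

\emph{Step 2: the matrix $D^2_{xy}c$ is singular a.e.} A minimizing path from $x\in B$ to $B'$ must meet $\partial\Omega$. Let $z=\omega_u$ be the first contact, so that $e=\dot\omega_0$ is a positive multiple of $z-x$. Near $z$, the domain is the subgraph of a Lipschitz function. Suppose that this function is differentiable at the point corresponding to $z$, and let $n$ be the outward normal there. We claim that $e\cdot n=0$.

Since $\omega_{u-r}=z-re\in\Omega$ for small $r>0$, we have $e\cdot n\geqslant0$. Write $\omega_{u+r}=z+re_r$, so that $|e_r|\leqslant|e|$ and $e_r\cdot n\leqslant o(1)$. If $e\cdot n>0$, then $|e+e_r|\leqslant2|e|-\delta$ for some $\delta>0$ and all small $r$. The segment from $\omega_{u-r}$ to $\omega_{u+r}$ lies in $\Omega$ once it is moved down by $o(r)$ in the graph coordinates. These two points are thus joined in $\Omega$ by a path of length at most $(2|e|-\delta)r+o(r)$. This contradicts minimality and proves the claim.

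Fix $x$. By Rademacher's theorem and the area formula for the map $(r,z)\mapsto r(z-x)$ on $(0,+\infty)\times\partial\Omega$, the claim shows that the possible initial velocities form a Lebesgue null set. For a.e.\ $x$, the map $y\mapsto\nabla_xc(x,y)$ is approximately differentiable a.e.\ by \eqref{eq:alex}, and its image is null. The area formula gives $\det D^2_{xy}c=0$ a.e.

\emph{Step 3: choice of the densities.} Fix $(x,y)$ at which \eqref{eq:alex} holds and $D^2_{xy}c$ is singular. The set $\{k:|D^2_{xy}c\,k|<1\}$ has infinite volume. Let $E$ be a bounded open subset of it, with volume $\Lambda|B(0,1)|$, where $\Lambda$ is large. Let $\mu_0$ and $\mu_1$ be uniform on $B(x,r)$ and $y+rE$. Then
\[
(1-s)\Hen(\mu_0)+s\Hen(\mu_1)=\Hen(\mu_0)-s\ln\Lambda.
\]
Take $r$ small, depending on $E$. By \eqref{eq:alex}, all minimizing paths between these two sets lie at time $s$ in one ball of radius $Cr$, where $C=3+|D^2_{xx}c|$ does not depend on $E$. By \eqref{eq:BB}, a curve of least action is a superposition of minimizing paths. Hence $\Hen(\mu_s)\geqslant\Hen(\mu_0)-d\ln C$, and it suffices to take $s\ln\Lambda>d\ln C$.
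\end{proof}

\begin{proof}[Proof of Theorem \ref{th:converse}]
Take $\mu_0,\mu_1,s$ from Lemma \ref{lm:shadow}, and let $A_*$ be the least action between $\mu_0$ and $\mu_1$.

We first check that $A_*$ is approached by curves with uniformly bounded densities. Reparametrize an optimal process $X$ so that it is at rest near $t=0$ and $t=1$; this costs arbitrarily little action. The interior cone condition and a partition of unity give a smooth field $\xi$ and $r_0>0$ such that $x+r(\xi(x)+z)\in\Omega$ whenever $x\in\Omega$, $|z|\leqslant1$ and $0\leqslant r\leqslant r_0$. Let $Z$ be uniform in the unit ball and independent of $X$. Let $\nu_t$ be the law of
\[
X_t+\delta\,t(1-t)\big(\xi(X_t)+Z\big).
\]
The action of this process tends to that of $X$ as $\delta\to0$. For fixed small $\delta$, the densities $\nu_t$ are uniformly bounded. Away from the endpoints this is due to $Z$. Near the endpoints, $\nu_t$ is a convolution of a bi-Lipschitz image of $\mu_0$ or $\mu_1$.

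For such a curve $\nu$, with optimal velocity $v$, and for small $\eta$, set $\beta_t=(1-\eta\nu_t)/(1-\eta)$. It is transported by $-\eta\nu v/(1-\eta\nu)$, so $A(\beta)\leqslant C_\nu\eta^2$. The plan $\eta\delta_\nu+(1-\eta)\delta_\beta$ is incompressible, and its boundary datum $\gamma_\eta$ does not depend on $\nu$. By the direct method, $\gamma_\eta$ has solutions for small $\eta$. Their action is at most $\eta(A_*+o(1))$ as $\eta\to0$.

Suppose that, along a sequence $\eta\to0$, some solution $Q_\eta$ has a convex averaged entropy. Split it according to the endpoints as $\eta Q'+(1-\eta)Q''$, and let $\mu^\eta_t=m_t(Q')$. This curve joins $\mu_0$ to $\mu_1$. By Jensen's inequality and the bound $\Hen(\beta_i)\leqslant C\eta^2$ for $i=0,1$,
\[
A(\mu^\eta)\leqslant A_*+o(1),\qquad\Hen(\mu^\eta_s)\leqslant\frac{H_{Q_\eta}(s)}\eta\leqslant(1-s)\Hen(\mu_0)+s\Hen(\mu_1)+C\eta.
\]
By compactness and lower semi-continuity, a limit point of $(\mu^\eta)$ contradicts Lemma \ref{lm:shadow}. Thus $\gamma_\eta$ has the required property for every small $\eta$.
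\end{proof}

\end{document}
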